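\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bQ}{\mathbf{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Linear spaces on systems of cubic forms]{Linear spaces on systems of cubic forms up to the Fano threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a fixed number field $K$ and a fixed $r$, we prove that any $r$ cubic forms over $K$ in $(\frac12+o(1))rm^2$ variables vanish on a common $m$-dimensional subspace defined over $K$. No smoothness or local solubility is assumed. Asymptotically, this is the number of variables at which the variety of such subspaces changes from general type to Fano. The main tool is an arithmetic Dvoretzky theorem: for fixed $k$, any $t$ quadratic forms in $t^{3/2+o(1)}$ variables become multiples of one sum of $k$ squares on a subspace defined over $K$.
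\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field. Birch~\cite{Birch57} proved that forms of odd degree over $K$ in sufficiently many variables vanish on a linear space of any prescribed dimension. For cubic forms, let $\Gamma_K(r,m)$ be the least $s$ such that any $r$ cubic forms in $K[x_1,\dots,x_s]$ vanish on a common vector subspace of $K^s$ of dimension $m$.

The case of small $m$ has recently seen great progress. Bonolis, Browning, Glas and Wang~\cite{BBGW} proved that $\Gamma_\Q(1,1)=10$, and Dietmann and Wooley~\cite{DW26} that $\Gamma_\Q(r,1)\le 30r^2+1$. Browning, Chan and Rome~\cite{BCR} found a rational line on every smooth cubic hypersurface in at least $23$ variables.

For large $m$, the bound
\begin{equation}\label{eq.old}
\Gamma_\Q(1,m)\le \tfrac52m^2+O(m)
\end{equation}
is due to Dietmann and Wooley~\cite{DW03}. Bernert and Hochfilzer~\cite{BH} sharpened its lower order terms. For $r\ge2$ the general estimates known to us, such as those of Lewis and Schulze-Pillot~\cite{LSP} and Dietmann~\cite{Dietmann}, involve higher powers of $m$.

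Geometry suggests what the answer should be. For a general system of $r$ cubic forms in $s$ variables, the $m$-dimensional subspaces on which it vanishes are parametrized by a smooth variety with canonical bundle
\[
\mathcal{O}\Big(r\binom{m+2}{2}-s\Big),
\]
see~\cite{DM}. When non-empty, this variety is Fano for $s>r\binom{m+2}2$, and then rational points are expected to be plentiful unless there is an obstruction. For $s<r\binom{m+2}2$ it is of general type, and rational points are expected to be scarce. Our main result reaches this threshold asymptotically, for all systems.

\begin{theorem}\label{thm.main}
Let $K$ be a number field and let $r\ge1$. Then for $m\ge2$ we have
\[
\Gamma_K(r,m)\le \tfrac12rm^2+O_{K,r}\big(m^{3/2}(\log m)^2\big).
\]
If $r=1$, or if $K$ is totally imaginary, the error term is $O_{K,r}(m(\log m)^3)$.
\end{theorem}

In particular, every rational cubic form in $s$ variables vanishes on a rational subspace of dimension at least $\sqrt{2s}-O((\log s)^3)$, where \eqref{eq.old} gives $\sqrt{2s/5}-O(1)$.

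A dimension count shows that $\Gamma_K(r,m)\ge rm^2/6$, so Theorem~\ref{thm.main} determines the order of growth in $m$ for every $r$ and $K$. That the constant $\frac12$ is best possible rests only on the heuristic above, and we do not prove it. Nor do we improve on~\cite{DW26} when $m$ is fixed and $r$ is large.

To enlarge an $m$-dimensional space by one vector, one has to solve about $\frac12rm^2$ linear equations, $rm$ quadratic equations and $r$ cubic equations. The quadratic equations cause two difficulties. The classical bounds ask for about $2t^2$ variables to solve $t$ of them, which accounts for the extra $2m^2$ in \eqref{eq.old}. Moreover they need not have a real solution. For $r=1$ the second difficulty is met in~\cite{DW03,BH} by descending from an imaginary quadratic field, but this descent gains nothing for $r\ge2$. The following theorem addresses both points.

\begin{theorem}\label{thm.round}
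Let $K$ be a number field and $k\ge2$. There is a constant $c=c(K,k)$ with the following property. If $Q_1,\dots,Q_t$ are quadratic forms over $K$ in
\[
s\ge c\,t^{3/2}(\log 2t)^2
\]
variables, then there are linearly independent $v_1,\dots,v_k\in K^s$ and $\lambda_1,\dots,\lambda_t\in K$ with
\begin{equation}\label{eq.round}
Q_i(z_1v_1+\dots+z_kv_k)=\lambda_i(z_1^2+\dots+z_k^2)\qquad(1\le i\le t).
\end{equation}
If $K$ is totally imaginary, then $s\ge c\,t(\log 2t)^3$ suffices.
\end{theorem}

There is no condition on signatures here. Over $\R$, statements of this kind are known as Dvoretzky theorems for polynomials, see Dol'nikov and Karasev~\cite{DK}.

Our proof starts with Kempf's theorem and minimal models, in the way these are used for cubic systems in~\cite{DW26}. Those methods give lower bounds for the ranks of the forms in a pencil. With fewer than $t^2$ variables, however, some ranks may be far smaller than the number of equations. This puts the system outside the scope of results such as Rydin Myerson's~\cite{RM}. We show instead that forms of small rank are \emph{rare}. Over finite fields this is Lemma~\ref{lem.count}, which is similar in spirit to the reverse Minkowski theorem~\cite{RSD}. On the minor arcs we apply the repulsion principle of~\cite{RM} at all scales in succession. At the real places we use a random construction.

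\subsection*{Notation}
We put $e(z)=e^{2\pi iz}$. The Euclidean norm is $|\cdot|$ and the maximum norm is $|\cdot|_\infty$. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_F$ the Frobenius norm and $\preceq$ the semidefinite order. A zero of $R$ forms is \emph{non-singular} if their Jacobian matrix has rank $R$ there.

\section{Deduction of Theorem \ref{thm.main}}

Assume Theorem~\ref{thm.round}. Write the cubic forms as $C_i(x)=\Phi_i(x,x,x)$ with $\Phi_i$ symmetric and trilinear, and suppose that they vanish on a subspace $\Lambda\subset K^s$ of dimension $m\ge1$. The space
\[
\{v\in K^s:\ \Phi_i(w,w',v)=0\text{ for all }w,w'\in\Lambda\text{ and all }i\}
\]
contains $\Lambda$. Let $L$ be a complement of $\Lambda$ in it, so that
\begin{equation}\label{eq.dimL}
\dim L\ge s-r\binom{m+1}2-m .
\end{equation}
For $w\in\Lambda$ and $v\in L$ we have
\begin{equation}\label{eq.expand}
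C_i(w+v)=3\Phi_i(w,v,v)+C_i(v).
\end{equation}

Put $k=\Gamma_K(r,r+1)$, which is finite by Birch's theorem. Suppose that $\dim L$ is large enough to apply Theorem~\ref{thm.round} to the $rm$ quadratic forms $\Phi_i(w,v,v)$ on $L$, where $w$ runs through a basis of $\Lambda$. We obtain a $k$-dimensional subspace $U\subset L$, a quadratic form $g$ on $U$ and linear forms $\lambda_1,\dots,\lambda_r$ on $\Lambda$ such that
\[
\Phi_i(w,v,v)=\lambda_i(w)g(v)\qquad(w\in\Lambda,\ v\in U).
\]
Let $\Lambda'$ be the common kernel of the $\lambda_i$, and let $U'\subset U$ be a subspace of dimension $r+1$ on which all $C_i$ vanish. By \eqref{eq.expand} the $C_i$ vanish on $\Lambda'\oplus U'$. We have given up at most $r$ dimensions and gained $r+1$, so this space has dimension at least $m+1$.

Starting from Birch's theorem for $m=1$ and using \eqref{eq.dimL}, induction now gives the first assertion of Theorem~\ref{thm.main}, as well as the assertion for totally imaginary fields.

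It remains to treat $r=1$ when $K$ has a real place. Here we use the descent due to Lewis, as in~\cite{DW03,BH}. Put $K'=K(\sqrt{-1})$ and $k=2\Gamma_{K'}(1,1)$. Over $K'$, a sum of $k$ squares vanishes on a subspace of dimension $k/2$. Thus if $\dim L\ge c\,m(\log 2m)^3$, Theorem~\ref{thm.round} over $K'$ yields a non-zero $z\in L\otimes K'$ with $C(z)=0$ and $\Phi(w,z,z)=0$ for all $w\in\Lambda$.

Write $z=u+\sqrt{-1}\,u'$ with $u,u'\in L$. If $u$ and $u'$ are linearly dependent, then $z$ is a multiple of a vector of $L$, and we adjoin that vector to $\Lambda$. Otherwise $\Lambda\oplus\langle u,u'\rangle$ has dimension $m+2$, and on this space
\[
C(w+\xi z+\eta\bar z)=3\xi\eta\,\big(2\Phi(w,z,\bar z)+\xi\Phi(z,z,\bar z)+\eta\Phi(z,\bar z,\bar z)\big).
\]
Both $C$ and the quadratic form $\xi\eta$ are defined over $K$, hence so is the linear form in brackets. Its kernel has dimension at least $m+1$, and we conclude by induction as before.\qed

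\section{Algebraic Preliminaries}

Let $\bQ=(Q_1,\dots,Q_R)$ be a system of quadratic forms in $N$ variables over a field $F$. For $\alpha\in F^R$ let
\[
B_\alpha(x,y)=\alpha\cdot\big(\bQ(x+y)-\bQ(x)-\bQ(y)\big).
\]
We identify $B_\alpha$ with its symmetric matrix, so that the gradient of $\alpha\cdot\bQ$ at $x$ is $B_\alpha x$. Two systems are \emph{equivalent} over $F$ if they differ by invertible linear changes of the forms and of the variables.

For a subspace $E\subset F^N$ put
\[
W(E)=\{\alpha\in F^R:\ B_\alpha(E,E)=0\}.
\]
We call $\bQ$ \emph{$\kappa$-regular over $F$} if $\dim W(E)\le\kappa^{-1}\codim E$ for every $E$. Taking $E=0$ and $E=\ker B_\alpha$, we see that then $\kappa R\le N$, and $\rank B_\alpha\ge\kappa$ for all $\alpha\ne0$.

We shall use a standard fact about symmetric matrices, which goes back to Flanders~\cite{Flanders}. If $B$ has rank $\rho$ and all minors of order $\rho+1$ of $B+zB'$ are divisible by $z^2$, then
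\begin{equation}\label{eq.flanders}
B'(\ker B,\ker B)=0 .
\end{equation}
To see this, use row and column operations to turn $B$ into an identity block padded with zeros, and expand the minors bordering this block to first order in $z$.

\begin{lemma}\label{lem.dim}
If $\bQ$ is $\kappa$-regular over $\C$, then for $\rho\ge0$ the cone $Z_\rho=\{\alpha\in\C^R:\rank B_\alpha\le\rho\}$ has dimension at most $\rho/\kappa$.
\end{lemma}
\begin{proof}
On an irreducible component of $Z_\rho$, choose a smooth point $\alpha$ at which the rank is maximal. By \eqref{eq.flanders}, the tangent space of the component at $\alpha$ lies in $W(\ker B_\alpha)$.
\end{proof}

Let $\bQ$ now consist of $t$ forms in $N$ variables, and let $B_i$ be the bilinear form attached to $Q_i$. The \emph{frame system} $\bQ^{[k]}$ consists of the quadratic forms
\[
Q_i(v_a)-Q_i(v_k)\quad(1\le a<k),\qquad B_i(v_a,v_b)\quad(1\le a<b\le k)
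\]
in $(v_1,\dots,v_k)\in F^{kN}$, where $1\le i\le t$. There are at most $tk^2$ of them. Its zeros are the tuples which satisfy \eqref{eq.round} for some $\lambda_i$. Equivalent systems have equivalent frame systems.

\begin{lemma}\label{lem.frame}
If $\bQ$ is $\kappa$-regular, then $\bQ^{[k]}$ is $\kappa/k^3$-regular. The union of $n$ systems in disjoint sets of variables, each of them $\kappa$-regular, is $\kappa/n$-regular.
\end{lemma}
\begin{proof}
A linear combination of the forms of $\bQ^{[k]}$ is given by vectors $\alpha_{ab}=\alpha_{ba}\in F^t$ with $\sum_a\alpha_{aa}=0$. Its bilinear form is $\sum_{a,b}B_{\alpha_{ab}}(v_a,v_b')$. Let $E\subset F^{kN}$ have codimension $h$, and let $E_1$ consist of the $v\in F^N$ whose images under all $k$ coordinate inclusions lie in $E$. Then $\codim E_1\le kh$. If the bilinear form vanishes on $E\times E$, then each $\alpha_{ab}$ lies in $W(E_1)$. This confines the combination to a space of dimension at most $k^3h/\kappa$.

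For the second assertion, intersect $E$ with each of the $n$ summands. Each intersection has codimension at most $\codim E$ in its summand.
\end{proof}

A system of $t$ forms in $N$ variables over $K$ is \emph{semistable} if the closure of its orbit under $\mathrm{SL}_t\times\mathrm{SL}_N$ does not contain $0$. In that case there is a homogeneous invariant $I$ of positive degree, with integer coefficients, such that $I(\bQ)\ne0$. For invertible matrices $A$ and $M$ it satisfies
\begin{equation}\label{eq.invariant}
I(A\cdot\bQ\circ M)=(\det A)^{d}(\det M)^{2td/N}I(\bQ),
\end{equation}
where both exponents are positive integers.

For a subspace $E\subset K^N$, let $t(E)$ be the dimension of the span of the restrictions $Q_i|_E$. The next lemma and parts (1) and (2) of Lemma~\ref{lem.models} are quadratic analogues of \cite[Lemmas 3.1, 3.2 and 4.1]{DW26}, and we follow the proofs given there.

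\begin{lemma}\label{lem.kempf}
If $t(E)\ge t\dim E/N$ for all subspaces $E\subset K^N$, then $\bQ$ is semistable.
\end{lemma}
\begin{proof}
The case $E=K^N$ shows that the forms are linearly independent. Suppose that $\bQ$ is not semistable. By Kempf~\cite[Corollary 4.3]{Kempf}, a one-parameter subgroup defined over $K$ drives $\bQ$ to $0$. After an equivalence over $K$ there are therefore integers $a_j$ and $b_i$ with $\sum a_j=\sum b_i=0$, such that $a_j+b_i+b_l>0$ whenever $x_ix_l$ occurs in $Q_j$.

Put $w_i=b_i-\min_l b_l$, and let $c_j$ be the least value of $w_i+w_l$ over the monomials of $Q_j$. Then $\sum_jc_j>(2t/N)\sum_iw_i$. For $u\ge0$ let $E_u$ be defined by $x_i=0$ for all $i$ with $w_i>u$. The form $Q_j$ vanishes on $E_u$ when $c_j>2u$. Hence
\[
\int_0^\infty(t-t(E_u))\,du\ge\frac12\sum_jc_j>\frac tN\sum_i w_i=\frac tN\int_0^\infty\codim E_u\,du,
\]
which contradicts the hypothesis.
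\end{proof}

\begin{lemma}\label{lem.models}
Let $\bQ$ be semistable over $K$, and suppose that $\kappa=N/(2t)-1$ is positive.
\begin{enumerate}
\item Under every embedding of $K$ in $\C$, the system is $\kappa$-regular over $\C$.
\item At every finite place $v$, it is equivalent over $K_v$ to an integral system whose reduction is $\kappa$-regular over the residue field.
\item At every real place, it is equivalent over $\R$ to a system $(x^TH_ix)_{i\le t}$ with symmetric matrices satisfying $\tr(H_iH_j)=\delta_{ij}$ and $\sum_iH_i^2\preceq(2t/N)\mathrm{Id}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with (2). Choose an equivalent integral system for which the valuation of $I$ is minimal, and let $\pi$ be a uniformizer. Suppose that, modulo $\pi$, the forms $\alpha\cdot\bQ$ with $\alpha$ in a space of dimension $j$ vanish identically on a subspace of codimension $h$. After unimodular changes we may multiply $h$ variables by $\pi$ and divide $j$ forms by $\pi$ without losing integrality. By \eqref{eq.invariant} and minimality, $h\ge Nj/(2t)$.

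Now let $j=\dim W(E)$ for a subspace $E$ over the residue field. In odd characteristic the corresponding forms vanish on $E$. In characteristic $2$ they restrict to squares of linear forms, and so vanish on a subspace of codimension at most $j$ in $E$. In both cases $\codim E+j\ge Nj/(2t)$, which proves (2).

For (1), carry out the same scaling over $\C$ with an indeterminate $z$ in place of $\pi$. The resulting value of $I$ is a polynomial in $z$, so again $h\ge Nj/(2t)$.

For (3), consider the closure of the orbit under $\mathrm{SL}_t(\R)\times\mathrm{SL}_N(\R)$. Choose a point $(H_i)$ of it which minimizes $\sum\|H_i\|_F^2$. This point is non-zero since $I$ does not vanish there. Differentiating along traceless symmetric matrices in the two factors, we find that both $(\tr H_iH_j)_{i,j}$ and $\sum H_i^2$ are scalar matrices. After rescaling, the $H_i$ are thus orthonormal and $\sum H_i^2=(t/N)\mathrm{Id}$. It remains to take a nearby point of the orbit and orthonormalize its matrices.
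\end{proof}

\section{The Dichotomy}

Either the forms in Theorem~\ref{thm.round} vanish on a $k$-dimensional subspace, or we can pass to a subspace on which they are semistable. In the second case we solve the frame system by means of the following three results. Each concerns a system of $R\ge1$ quadratic forms in $N$ variables.

\begin{theorem}\label{thm.finite}
If a system over $\F_q$ is $\kappa$-regular with $\kappa\ge64\lceil\log_2(N+1)\rceil^3$, then it has a non-singular zero over $\F_q$.
\end{theorem}

\begin{theorem}\label{thm.real}
There is an absolute constant $c_0>0$ with the following property. Let $G_1,\dots,G_R$ be real symmetric $N\times N$ matrices with
\[
\tr G_j=0,\qquad\tr(G_iG_j)=\delta_{ij},\qquad\sum_jG_j^2\preceq\epsilon\,\mathrm{Id}.
\]
If $\epsilon R^{1/2}(\log2N)^2\le c_0$, then the forms $x^TG_jx$ have a non-singular real zero.
\end{theorem}

\begin{theorem}\label{thm.hasse}
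Let a system over $\Q$ be $\kappa$-regular over $\C$, with $\kappa\ge160\log2N$. If it has a non-singular zero over $\R$ and over every $\Q_p$, then it has a non-trivial rational zero.
\end{theorem}

\subsection{Proof of Theorem \ref{thm.round}}
We may assume that $s$ is the least integer satisfying the stated inequality. Let $\Lambda\subset K^s$ be a maximal subspace on which all $Q_i$ vanish. If $\dim\Lambda\ge k$, then \eqref{eq.round} holds with all $\lambda_i=0$.

Otherwise, take a complement of $\Lambda$ in the space of vectors orthogonal to $\Lambda$ for every $B_i$. For large $c$ it has dimension at least $s-(t+1)k\ge s/2$. By the maximality of $\Lambda$ it contains no non-trivial common zero of the $Q_i$. Among its non-zero subspaces $E$, choose one with $\dim E/t(E)$ maximal. Put $N=\dim E$ and $t_0=t(E)$, and let $\bQ$ be a basis of the span of the forms $Q_i|_E$. Then
\[
N\le s,\qquad 1\le t_0\le t,\qquad N/t_0\ge s/(2t),
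\]
and $\bQ$ is semistable by Lemma~\ref{lem.kempf}.

Let $n=[K:\Q]$. By Lemmas~\ref{lem.frame} and~\ref{lem.models}, the system $\bQ^{[k]}$ is $\kappa$-regular with $\kappa=s/(8tk^3)$, both over $\C$ and, for a suitable model, over each residue field. If $c$ is large, then in either case of the theorem
\[
\kappa/n\ge 160\lceil\log_2(2nks)\rceil^3 .
\]
Theorem~\ref{thm.finite} and Hensel's lemma give a non-singular zero of $\bQ^{[k]}$ at every finite place. The variety of non-singular zeros is thus non-empty, so it also has a point at every complex place.

At a real place, take $H_i$ as in Lemma~\ref{lem.models}(3), and let $(S_b)$ be an orthonormal basis of the traceless symmetric $k\times k$ matrices. Then $\bQ^{[k]}$ is equivalent to the system with matrices $H_i\otimes S_b$. These are traceless and orthonormal, there are at most $tk^2$ of them, and
\[
\sum_{i,b}(H_i\otimes S_b)^2\preceq\frac{2t_0k^2}{N}\mathrm{Id}\preceq\frac{4tk^2}{s}\mathrm{Id}.
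\]
Since $s\ge c\,t^{3/2}(\log2t)^2$ when $K$ has a real place, Theorem~\ref{thm.real} applies for large $c$.

Restricting scalars turns $\bQ^{[k]}$ into a system over $\Q$ in $nkN$ variables, with non-singular zeros over $\R$ and all $\Q_p$. Over $\C$ it is equivalent to the union of the $n$ conjugates of $\bQ^{[k]}$ in disjoint sets of variables, so it is $\kappa/n$-regular. Theorem~\ref{thm.hasse} now gives $v_1,\dots,v_k\in E$, not all zero, which satisfy \eqref{eq.round}. Since the $Q_i$ have no non-trivial common zero in $E$, some $\lambda_i$ is non-zero. The Gram matrix of the $v_a$ for this $Q_i$ is invertible, so they are linearly independent.\qed

\section{Zeros over finite fields}

In this section $\bQ$ is $\kappa$-regular over $\F_q$. We write $\ell=\lceil\log_2(N+1)\rceil$ and $\rho(\alpha)=\rank B_\alpha$. The idea of the next lemma is that a single generic combination of many forms of small rank determines a small subspace containing all of them.

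\begin{lemma}\label{lem.count}
If $\kappa\ge1$ and $\rho\ge1$, there are at most $q^{4\ell^3\rho/\kappa}$ vectors $\alpha\in\F_q^R$ with $\rho(\alpha)\le\rho$.
\end{lemma}
\begin{proof}
For real $D>0$, let $\nu(D)$ be the largest number of such $\alpha$ in a subspace of dimension at most $D$. Put $D_0=2\ell\rho/\kappa$. We claim that
\begin{equation}\label{eq.halving}
\nu(D)\le q^{2\ell D_0}\nu(D/2).
\end{equation}
This is trivial for $D<D_0$. Otherwise put $j=\lfloor D/D_0\rfloor$, and let $V$ be a subspace attaining $\nu(D)$.

Take any $\alpha_1,\dots,\alpha_j\in V$ with $\rho(\alpha_i)\le\rho$. A non-zero minor of $\sum z_iB_{\alpha_i}$ has degree at most $N<q^\ell$ in the $z_i$. We may therefore choose the $z_i\in\F_{q^\ell}$ so that this matrix attains its generic rank. Put $\sigma=\sum z_i\alpha_i\in V\otimes\F_{q^\ell}$. By \eqref{eq.flanders}, each $B_{\alpha_i}$ vanishes on $\ker B_\sigma\times\ker B_\sigma$. Thus all $\alpha_i$ lie in $W(E_\sigma)$, where $E_\sigma=\F_q^N\cap\ker B_\sigma$.

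Since $B_\sigma$ has rank at most $j\rho$, the codimension of $E_\sigma$ is at most $\ell j\rho$. Hence
\[
\dim W(E_\sigma)\le\ell j\rho/\kappa\le D/2.
\]
There are at most $q^{\ell D}$ possibilities for $\sigma$, and each arises from at most $\nu(D/2)^j$ tuples. Therefore $\nu(D)^j\le q^{\ell D}\nu(D/2)^j$. As $D/j\le2D_0$, this proves \eqref{eq.halving}.

Finally $R\le N<2^\ell$, and $\nu(D)=1$ for $D<1$. Applying \eqref{eq.halving} $\ell$ times gives $\nu(R)\le q^{2\ell^2D_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.finite}}
Since $\kappa\ge64\ell^3$ and $\rho(\alpha)\ge\kappa$ for $\alpha\ne0$, Lemma~\ref{lem.count} gives
\begin{equation}\label{eq.small}
\sum_{\alpha\ne0}q^{-\rho(\alpha)/4}\le\sum_{\rho\ge64}2^{-\rho/8}<\frac14 .
\end{equation}
Fix a non-trivial additive character $\psi$. If the bilinear form of a quadratic form $Q$ has rank $\rho$, then the mean of $\psi(Q(x))$ has modulus at most $q^{-\rho/2}$. This follows on squaring, in any characteristic. By orthogonality and \eqref{eq.small}, the system therefore has at least $\frac34q^{N-R}$ zeros.

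Every singular zero lies in $\ker B_\alpha$ for some $\alpha\ne0$. The restriction of $B_\beta$ to this kernel has rank at least $\rho(\beta)-2\rho(\alpha)$, so
\[
q^{-N}\Big|\sum_{x\in\ker B_\alpha}\psi(\beta\cdot\bQ(x))\Big|\le\min\big(q^{-\rho(\alpha)},q^{-\rho(\beta)/2}\big)\le q^{-\rho(\alpha)/2-\rho(\beta)/4}.
\]
Summing over $\alpha\ne0$ and all $\beta$, we find at most $\frac14\cdot\frac54q^{N-R}$ singular zeros. Hence some zero is non-singular.\qed

\section{Real zeros}

We prove Theorem~\ref{thm.real} by applying one approximate Newton step to a Gaussian vector, and then a fixed point argument. All implied constants in this section are absolute. Put $\mathcal L=\log2N$ and $\delta=\epsilon R^{1/2}\mathcal L^2$, so that $\delta\le c_0$ is small. Taking traces in the hypothesis gives $R\le\epsilon N\le N$.

For $u\in\R^R$ write $G_u=\sum u_jG_j$. For $y\in\R^N$ write $G(y)=(y^TG_jy)_j$, and let $J(y)$ be the $N\times R$ matrix with columns $G_jy$. The hypotheses imply
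\begin{equation}\label{eq.basic}
\|J(y)\|\le\epsilon^{1/2}|y|,\quad |G(y)|\le\epsilon^{1/2}|y|^2,\quad\|G_u\|\le\epsilon^{1/2}|u|,\quad\|G_u\|_F=|u|.
\end{equation}

Let $x,x'\in\R^N$ be independent standard Gaussian vectors. We need three standard facts. First, a centred $d_1\times d_2$ matrix $Z$ with jointly Gaussian entries satisfies
\begin{equation}\label{eq.tropp}
\E\|Z\|\le\Big(2\log(d_1+d_2)\max\big(\|\E ZZ^T\|,\|\E Z^TZ\|\big)\Big)^{1/2},
\end{equation}
see \cite[Theorem 4.1.1]{Tropp}. Secondly, for a symmetric bilinear map $b$ with matrix values, Jensen's inequality and the independence of $x+x'$ and $x-x'$ give
\begin{equation}\label{eq.decouple}
\E\|b(x,x)-\E b(x,x)\|\le\E\|b(x+x',x-x')\|=2\,\E\|b(x,x')\|.
\end{equation}
Thirdly, the Hanson--Wright inequality~\cite{RV} says that for a fixed matrix $B$ and $T>0$ we have
\begin{equation}\label{eq.hw}
|x^TBx-\tr B|\ll T^{1/2}\|B\|_F+T\|B\|
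\end{equation}
with probability at least $1-2\exp(-T)$.

\begin{lemma}\label{lem.moments}
Put $M=J(x)^TJ(x)$ and $A=-\frac12\sum_j(x^TG_jx)G_j$. Then
\[
\E\|M-\mathrm{Id}\|+\E\|A\|\ll\epsilon^{1/2}\mathcal L .
\]
\end{lemma}
\begin{proof}
Write $J=J(x)$. We have $\E J^TJ=\mathrm{Id}$ and $\E JJ^T=\sum G_j^2$, so \eqref{eq.tropp} gives $\E\|J\|\ll\mathcal L^{1/2}$.

The matrix $A$ has mean zero because the $G_j$ are traceless. For fixed $x$, the Gaussian matrix $Z=\sum_j(x^TG_jx')G_j$ satisfies
\[
\E_{x'}Z^2=\sum_{i,j}M_{ij}G_iG_j\preceq\epsilon\|J\|^2\,\mathrm{Id}.
\]
The bound for $A$ now follows from \eqref{eq.tropp} and \eqref{eq.decouple}.

For $M$ we must instead consider $Z=J^TJ(x')$. Here $\|\E_{x'}ZZ^T\|\le\epsilon\|J\|^2$ and $\|\E_{x'}Z^TZ\|=\|Y\|^2$, where $Y\colon\R^R\to(\R^N)^R$ is given by $Yu=(G_uG_jx)_j$. The matrix of $Y$ is Gaussian in $x$, and
\[
\E|Yu|^2=\tr\Big(G_u^2\sum_jG_j^2\Big)\le\epsilon|u|^2.
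\]
For $X=(X_j)\in(\R^N)^R$ we also have
\[
\E|Y^TX|^2=\sum_i\Big|\sum_jG_jG_iX_j\Big|^2\le\epsilon\sum_{i,j}|G_iX_j|^2\le\epsilon^2|X|^2.
\]
Hence $\E\|Y\|\ll(\epsilon\mathcal L)^{1/2}$ by \eqref{eq.tropp}. Another application of \eqref{eq.tropp} gives $\E\|Z\|\ll\epsilon^{1/2}\mathcal L$, and we conclude by \eqref{eq.decouple} with $b(x,x')=\frac12(Z+Z^T)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.real}}
We have $\E|G(x)|^2=2R$ and $\E|x|^2=N$. Put $a=C\epsilon^{1/2}\mathcal L$ for a large absolute constant $C$, so that $a\ll\delta^{1/2}$. By Lemma~\ref{lem.moments} and Markov's inequality, with probability at least $3/4$ we have
\begin{equation}\label{eq.event}
\|M-\mathrm{Id}\|\le a,\qquad\|A\|\le a,\qquad|G(x)|\le CR^{1/2},\qquad|x|\le CN^{1/2}.
\end{equation}

We next estimate $G(Ax)$ and $J(Ax)$. Since $A$ depends on $x$, we use a union bound. Consider the set of pairs $(\alpha,u)\in\R^R\times\R^R$ with
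\[
|\alpha|\le CR^{1/2},\qquad\|G_\alpha\|\le a,\qquad|u|=1.
\]
It contains an $N^{-3}$-net with $\exp(O(R\mathcal L))$ elements. For such a pair, put $B=G_\alpha G_uG_\alpha$ and $B'=G_\alpha G_u^2G_\alpha$. By \eqref{eq.basic},
\begin{align*}
|\tr B|&\ll aR^{1/2},&\|B\|_F&\le a^2,&\|B\|&\le a^2\epsilon^{1/2},\\
\tr B'&\le a^2,&\|B'\|_F&\le a^2\epsilon^{1/2},&\|B'\|&\le a^2\epsilon .
\end{align*}
Take $T$ to be a large multiple of $R\mathcal L$. Then with probability at least $3/4$, the estimate \eqref{eq.hw} holds for $B$ and $B'$ at all points of the net. Fix an $x$ for which this and \eqref{eq.event} both hold.

Passing from the net to an arbitrary pair changes $x^TBx$ and $x^TB'x$ by $O(N^{-2})$, which is $O(a^2)$. We may thus take $\alpha=-\frac12G(x)$, for which $G_\alpha=A$. Then $x^TBx=u\cdot G(Ax)$ and $x^TB'x=|J(Ax)u|^2$. Maximizing over $u$, we obtain
\begin{align*}
|G(Ax)|&\ll aR^{1/2}+a^2(R\mathcal L)^{1/2}+a^2\epsilon^{1/2}R\mathcal L\ll\delta\epsilon^{-1/2},\\
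\|J(Ax)\|^2&\ll a^2(1+\epsilon R\mathcal L)\ll\delta .
\end{align*}

Put $x_1=x+Ax$ and $J_1=J(x_1)=J(x)+J(Ax)$. If $c_0$ is small, the least singular value of $J_1$ is at least $\frac12$. Moreover
\[
G(x_1)=(\mathrm{Id}-M)G(x)+G(Ax),
\]
so that $\omega=|G(x_1)|$ satisfies $\omega\ll\delta\epsilon^{-1/2}$. We may assume that $\epsilon^{1/2}\omega\le\frac18$. By \eqref{eq.basic}, the map
\[
y\mapsto-\tfrac12J_1(J_1^TJ_1)^{-1}\big(G(x_1)+G(y)\big)
\]
sends the ball $|y|\le2\omega$ into itself. By Brouwer's theorem it has a fixed point $y$, and then
\[
G(x_1+y)=G(x_1)+2J_1^Ty+G(y)=0.
\]
Since $\|J(y)\|\le\frac14$, the matrix $J(x_1+y)$ has rank $R$.\qed

\section{Weyl Differencing}

We turn to Theorem~\ref{thm.hasse}. We may assume that the system $\bQ$ has integer coefficients. From now on implied constants may depend on $\bQ$. Let $\mathcal B\subset[-\frac12,\frac12]^N$ be a fixed box containing a non-singular real zero in its interior. For large $P$ put
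\[
S(\alpha)=P^{-N}\sum_{x\in P\mathcal B\cap\Z^N}e(\alpha\cdot\bQ(x)).
\]
The following lemma is a version of the repulsion principle in~\cite{RM}.

\begin{lemma}\label{lem.repulsion}
Let $\alpha,\beta\in\R^R$ with $\beta\ne0$, and let $\eta>0$. If $\rho$ of the eigenvalues of $B_\beta$ have modulus at least $\eta|\beta|$, then
\[
|S(\alpha)S(\alpha+\beta)|^2\ll_\eta(\log P)^N\Big(|\beta|+\frac1{P^2|\beta|}\Big)^\rho .
\]
\end{lemma}
\begin{proof}
In $S(\alpha+\beta)\overline{S(\alpha)}$, write the summation variables as $x+h$ and $x$. For fixed $h$, the sum over $x$ runs over a box with sides at most $P$. Its phase is $\beta\cdot\bQ(x)$ plus a polynomial of degree at most one. Weyl differencing and the usual counting argument, as in \cite[\S2]{Birch62}, give
\[
|S(\alpha)S(\alpha+\beta)|^2\ll(\log P)^NP^{-N}\mathcal N,
\]
where $\mathcal N$ counts the $y\in\Z^N$ with $|y|_\infty\le P$ for which every coordinate of $B_\beta y$ is within $P^{-1}$ of an integer.

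Put $X=\min(P,c_1/|\beta|)$, where $c_1>0$ is so small that $|z|_\infty\le X$ implies $|B_\beta z|_\infty\le\frac12$. If $X<1$ the lemma is trivial. Otherwise, split the range of $y$ into $O((P/X)^N)$ cubes of side $X$. Two counted points in the same cube differ by a vector $z$ with $|B_\beta z|_\infty\le2/P$. In an orthonormal eigenbasis of $B_\beta$, all coordinates of $z$ are $O(X)$, and $\rho$ of them are $O_\eta(1/(P|\beta|))$. Thus
\[
P^{-N}\mathcal N\ll_\eta X^{-\rho}\Big(1+\frac1{P|\beta|}\Big)^\rho\ll\Big(|\beta|+\frac1{P^2|\beta|}\Big)^\rho.\qedhere
\]
\end{proof}

Two points at which $S$ is large can therefore be close only if their difference is nearly a form of small rank. By Lemma~\ref{lem.dim}, this leaves few directions at each scale.

\begin{lemma}\label{lem.level}
Fix $\tau\ge N^{-2}$, and let $\mathcal A_\tau=\{\alpha\in[0,1]^R:|S(\alpha)|\ge P^{-\tau}\}$. Then
\[
\vol\mathcal A_\tau\ll_{\tau,\varepsilon}P^{-2R+\tau/4+\varepsilon}
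\]
for every $\varepsilon>0$.
\end{lemma}
\begin{proof}
Let $D$ be a large constant. By compactness there is an $\eta>0$ with the following property: if $|\beta|=1$ and at most $\rho$ eigenvalues of $B_\beta$ have modulus at least $\eta$, then $\beta$ is within $1/D$ of $Z_\rho\cap\R^R$. The points of the unit ball within $1/D$ of $Z_\rho\cap\R^R$ can be covered by $C_1D^{\dim Z_\rho}$ sets of diameter at most $1/D$, where $C_1$ does not depend on $D$. This is the standard covering estimate for real algebraic sets, see~\cite{Wongkew}.

Let $n_j$ be the least number of subsets of $\mathcal A_\tau$ of diameter at most $D^{-j}$ which cover it. For $0\le j<j_1=\lfloor2\log P/\log D\rfloor$, write
\[
D^{-j}=P^{-\theta_j},\qquad\mu_j=\min(\theta_j,2-\theta_j).
\]
Fix a point $\alpha$ in one of these sets, and let $\alpha+\beta$ be another point of the same set. Suppose that $|\beta|>D^{-j-1}$, and let $\rho$ be the number of eigenvalues of $B_\beta$ of modulus at least $\eta|\beta|$. Lemma~\ref{lem.repulsion} gives
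\[
P^{-4\tau}\ll_D(\log P)^NP^{-\rho\mu_j},
\]
whence $\rho\le5\tau/\mu_j$ for large $P$. Here $1/0$ is read as $\infty$. Thus $\beta$ lies within $D^{-j-1}$ of the real points of the cone $Z_{5\tau/\mu_j}$. This is also true when $|\beta|\le D^{-j-1}$. By Lemma~\ref{lem.dim},
\[
n_{j+1}\le C_1D^{d_j}n_j,\qquad d_j=\min\Big(R,\frac{5\tau}{\kappa\mu_j}\Big).
\]

Choose $D$ so large that $C_1^{j_1}\le P^{\varepsilon/2}$. The quantity $\frac{\log D}{\log P}\sum_{j<j_1}d_j$ is a Riemann sum. As $P\to\infty$ it tends to
\[
2\int_0^1\min\Big(R,\frac{5\tau}{\kappa\mu}\Big)d\mu\le\frac{10\tau}\kappa\Big(1+\log^+\frac{\kappa R}{5\tau}\Big)\le\frac{40\tau\log2N}{\kappa}\le\frac\tau4,
\]
where we used $\kappa R\le N$ and $\tau\ge N^{-2}$. Hence $n_{j_1}\ll P^{\tau/4+\varepsilon}$. Each set in the last covering has volume $O_D(P^{-2R})$, and the lemma follows.
\end{proof}

\section{The Circle Method}

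The number of integer zeros of $\bQ$ in $P\mathcal B$ is $P^N\int_{(\R/\Z)^R}S(\alpha)\,d\alpha$. For $\xi>0$, let $\mathfrak M(\xi)\subset(\R/\Z)^R$ be the union of the boxes
\[
|\alpha-a/q|_\infty\le P^{-2+\xi},\qquad 1\le q\le P^\xi,\quad a\in(\Z/q\Z)^R,\quad\gcd(a,q)=1.
\]
Put $\Delta=1/(20R)$, and let $\mathfrak m$ be the complement of $\mathfrak M(\Delta)$.

\subsection{The minor arcs}
Let $V^*\subset\C^N$ be the locus where the Jacobian matrix of $\bQ$ has rank less than $R$. Birch \cite[Lemma 4.3]{Birch62} showed that for $0<\theta\le1$ and $\alpha\notin\mathfrak M(R\theta)$ one has
\[
S(\alpha)\ll P^{-\theta\codim(V^*)/2+\varepsilon}.
\]
Since there is a non-singular zero, $\codim V^*\ge1$. For large $P$ we thus have $|S(\alpha)|\le P^{-\tau_0}$ on $\mathfrak m$, where $\tau_0=1/(60R^2)\ge N^{-2}$.

Let $\tau$ run through $\tau_0,2\tau_0,4\tau_0,\dots$ until it exceeds $2R+1$. By Lemma~\ref{lem.level}, the set on which $P^{-2\tau}\le|S(\alpha)|\le P^{-\tau}$ contributes $O(P^{-2R-\tau/2+\varepsilon})$ to the integral of $|S|$. Therefore
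\begin{equation}\label{eq.minor}
\int_{\mathfrak m}|S(\alpha)|\,d\alpha\ll P^{-2R-\tau_0/3}.
\end{equation}

\subsection{The major arcs}
Put
\[
S_{q,a}=q^{-N}\sum_{x\bmod q}e(a\cdot\bQ(x)/q),\qquad \mathcal I(\gamma)=\int_{\mathcal B}e(\gamma\cdot\bQ(x))\,dx .
\]
Splitting into residue classes modulo $q$ gives
\[
S(a/q+P^{-2}\gamma)=S_{q,a}\mathcal I(\gamma)+O\big(q(1+|\gamma|)P^{-1}\big).
\]
For $\xi\in\{\Delta,2\Delta\}$ the boxes making up $\mathfrak M(\xi)$ are disjoint. The error term contributes $O(P^{-2R-1+(2R+3)\xi})=O(P^{-2R-1/2})$ to an integral over $\mathfrak M(\xi)$. In particular,
\[
P^{2R}\int_{\mathfrak M(\xi)}|S(\alpha)|\,d\alpha=\mathcal T(P^\xi)+O(P^{-1/2}),
\]
where
\[
\mathcal T(X)=\sum_{q\le X}\ \sum_{\gcd(a,q)=1}|S_{q,a}|\int_{|\gamma|_\infty\le X}|\mathcal I(\gamma)|\,d\gamma .
\]
Comparing the two values of $\xi$ and using \eqref{eq.minor}, we find that $\mathcal T(X^2)-\mathcal T(X)\ll X^{-c_2}$ for some $c_2>0$. Hence $\mathcal T$ is bounded. It follows that the singular series and the singular integral
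\[
\mathfrak S=\sum_{q\ge1}\ \sum_{\gcd(a,q)=1}S_{q,a},\qquad\mathfrak I=\int_{\R^R}\mathcal I(\gamma)\,d\gamma
\]
both converge absolutely. Together with \eqref{eq.minor}, this shows that the number of zeros in $P\mathcal B$ is $(\mathfrak S\mathfrak I+o(1))P^{N-2R}$.

The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities. Each of these is positive by Hensel's lemma, so $\mathfrak S>0$. By Fourier inversion for the Fej\'er kernel and dominated convergence,
\[
\mathfrak I=\lim_{T\to\infty}\int_{\mathcal B}\prod_{i=1}^RT\max\big(0,1-T|Q_i(x)|\big)\,dx .
\]
This is positive by the implicit function theorem at the non-singular zero inside $\mathcal B$. Since $N>2R$, there is a non-trivial integer zero. This proves Theorem~\ref{thm.hasse}, and with it Theorems~\ref{thm.round} and~\ref{thm.main}.\qed

\end{document}
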